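\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Hom}{\operatorname{Hom}\nolimits}
\newcommand{\Ext}{\operatorname{Ext}\nolimits}
\newcommand{\Ker}{\operatorname{Ker}\nolimits}
\newcommand{\GL}{\operatorname{GL}\nolimits}
\newcommand{\HH}{\operatorname{H}\nolimits}
\newcommand{\MF}{\operatorname{\mathbf{MF}}\nolimits}
\newcommand{\HMF}{\operatorname{\mathbf{HMF}}\nolimits}
\newcommand{\sing}{\operatorname{\mathbf{D_{sg}}}\nolimits}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Complete intersections with equivalent singularity categories]{Non-isomorphic complete intersections with equivalent singularity categories}
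\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every dimension $d \ge 2$ and every codimension $c \ge 2$, there are infinitely many pairwise non-isomorphic complex isolated complete intersection singularities whose singularity categories are equivalent as triangulated categories. This follows from a determinacy theorem over any field: if the equations have order $m$ and their leading forms define a smooth projective complete intersection, then the singularity category does not depend on the terms of degree greater than $(d+2c+3)m/2+d+c$.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec:intro}

The singularity category $\sing(R)$ of a noetherian ring, introduced by Buchweitz \cite{Buchweitz} and Orlov \cite{Orlov1}, is the bounded derived category modulo the perfect complexes. For a hypersurface it is the homotopy category of Eisenbud's matrix factorizations \cite{Eisenbud}. In higher codimension, Bergh and Jorgensen \cite{BerghJorgensen} identified certain thick subcategories of $\sing(R)$ with such homotopy categories, and deduced that these can be equivalent although the base rings are not isomorphic. This raises the question of whether the \emph{whole} singularity category determines a complete intersection.

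For complete isolated singularities, the known results point towards rigidity. Puthenpurakal \cite{Puthenpurakal} proved that a triangle equivalence preserves the codimension of a complete intersection, and also the dimension if the codimension is at least two. In particular, in this range there is no analogue of Kn\"orrer periodicity \cite{Knorrer}. Hua and Keller \cite{HuaKeller} showed that a complex isolated hypersurface singularity is determined by its dimension and its dg singularity category, and for simple singularities the triangulated category suffices, also in positive characteristic \cite{Takashima}. In Kalck's list \cite{Kalck} of the known singular equivalences between commutative complete local $\mathbb C$-algebras, the only ones that involve Gorenstein rings are those of Kn\"orrer.

We show that the answer to the question is nevertheless negative. For all $d \ge 2$ and $c \ge 2$, there are families of isolated complete intersection singularities of dimension $d$ and codimension $c$, with arbitrarily many moduli, along which the singularity category is constant (Theorem \ref{Thm:main}). Example \ref{Ex:surface} gives an explicit pair of normal surface singularities of codimension two.

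The equivalences come from a general result, Theorem \ref{Thm:determinacy}. Suppose that the equations have order $m$, and that their leading forms define a smooth complete intersection. Then the singularity category is unchanged by every perturbation of order greater than $(d+2c+3)m/2+d+c$. In our examples, the ring itself is changed by perturbations of order as high as $(d+2c-1)m-2(d+c)$. When $d+2c$ and $m$ are large, this is almost twice the first number.

The proof starts from the description of $\sing(R)$ by matrix factorizations due to Orlov \cite{Orlov2} and Burke and Walker \cite{BurkeWalker1, BurkeWalker2}. On the blow-up of the closed point, we compare a matrix factorization with a factorization of the strict transform, which is nonsingular. The resulting homotopies have poles, whose orders are bounded because $\Ext$ vanishes above the dimension of the exceptional divisor. The idea that such vanishing can hide a deformation from a triangulated category is familiar from the work of Rizzardo and Van den Bergh \cite{RVdB}, and the correction of approximate morphisms goes back to Maranda \cite{Maranda}. We do not settle the question in dimensions zero and one, and we make no claim about dg enhancements.

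\section{Preliminaries}\label{Sec:pre}

\subsection*{Matrix factorizations}

Let $S$ be a commutative ring graded by the even integers, and $w \in S$ an element of degree two. A \emph{factorization} of $w$ is a graded $S$-module $X$ with an $S$-linear map $D$ of degree one such that $D^2=w \cdot 1_X$. It is a \emph{matrix factorization} if $X$ is finitely generated and free. The homogeneous maps between two factorizations form a complex $\Hom_S(X,Y)$, with differential $\phi \mapsto D\phi-(-1)^{|\phi|}\phi D$. The \emph{morphisms} are the cycles of degree zero. The cone of a morphism $\alpha \colon X \to Y$ is
$$C_\alpha = \left( \Sigma X \oplus Y, \left[ \begin{smallmatrix} -D & 0 \\ \alpha & D \end{smallmatrix} \right] \right).$$
More generally, a bounded complex of factorizations has a total factorization. We often use the fact that the total complex of a bounded exact complex of complexes is acyclic.

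The matrix factorizations form a Frobenius category $\MF(S,w)$, whose stable category is the homotopy category $\HMF(S,w)$. We recall the standard way to define a triangle functor on the latter.

\begin{lemma}\label{Lem:delta}
Let $\Phi$ be an additive functor from $\MF(S,w)$ to a triangulated category, vanishing on the contractible objects. Suppose that every short exact sequence $X \to Y \to Z$ is assigned a map $\omega \colon \Phi Z \to \Sigma \Phi X$ which completes its image to a distinguished triangle, and that $\omega$ is natural in the sequence. Then $\Phi$ induces a triangle functor on $\HMF(S,w)$.
\end{lemma}

\begin{proof}
The sequences $X \to C_{1_X} \to \Sigma X$ give a natural isomorphism $\xi \colon \Phi \Sigma \to \Sigma \Phi$. Every distinguished triangle in $\HMF(S,w)$ comes from a short exact sequence $X \to Y \to Z$. Its third map $\gamma \colon Z \to \Sigma X$ is part of a morphism from this sequence to $X \to C_{1_X} \to \Sigma X$ which is the identity on $X$; cf.\ \cite[Chapter I.2]{Happel}. Naturality gives $\xi \circ \Phi\gamma = \omega$.
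\end{proof}

\subsection*{Complete intersections}

Let $k$ be a field, $Q=k[[x_1,\dots,x_n]]$, and $\n$ the maximal ideal of $Q$. Let $2 \le c \le n$ and $m \ge 2$, take $f_1,\dots,f_c \in \n^m$, and denote by $f_i^*$ the part of $f_i$ of degree $m$. We say that $f=(f_1,\dots,f_c)$ is \emph{ordinary of order $m$} if the Jacobian matrix of $f_1^*,\dots,f_c^*$ has rank $c$ at every common zero of these forms in $\PP^{n-1}(\overline{k})$. In this case $f$ is a regular sequence, and $R=Q/(f)$ is an isolated singularity of dimension $n-c$. We assume from now on that $f$ is ordinary.

Let $\Gamma=Q[\chi_1,\dots,\chi_c]$, with each $\chi_i$ of degree two, and put $W=\sum \chi_i f_i$. Write $W=\sum x_jw_j$ with $w_j \in \n\Gamma$ of degree two. The \emph{Koszul factorization} $K$ of $W$ is the exterior algebra over $\Gamma$ on generators $\theta_1,\dots,\theta_n$ of degree $-1$, with
$$D=\sum_{j=1}^n (x_j\theta_j^*+w_j\theta_j).$$
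Note that $K/\n K$ has zero differential and does not depend on $W$. Let $\check C_\chi$ be the \v Cech complex $\bigoplus_i \Gamma_{\chi_i} \to \bigoplus_{i<j}\Gamma_{\chi_i\chi_j} \to \cdots$, starting in degree zero. For $X \in \MF(\Gamma,W)$, we consider the graded $k[\chi]$-module
$$h(X)=\HH^*(X/\n X \otimes_\Gamma \check C_\chi),$$
which is finite dimensional in each degree.

\begin{lemma}\label{Lem:BW}
The category $\sing(R)$ is a Verdier quotient of $\HMF(\Gamma,W)$. It is idempotent complete, and generated as a thick subcategory by $K$, which corresponds to the residue field. Moreover, there are natural isomorphisms
$$\Hom_{\sing(R)}(K,\Sigma^iX) \simeq \HH^i(\Hom_\Gamma(K,X)\otimes_\Gamma \check C_\chi) \simeq h^{i-n}(X).$$
\end{lemma}

\begin{proof}
By \cite[Theorem 1]{BurkeWalker2}, the category $\sing(R)$ is equivalent to the homotopy category of locally free factorizations of $W$ on $\PP^{c-1}_Q$, modulo the locally contractible ones. By \cite[Theorem 1]{BurkeWalker1}, the morphisms in this category are given by the hypercohomology of the mapping complex. Sheafification therefore gives a triangle functor $\HMF(\Gamma,W) \to \sing(R)$, and the first isomorphism.

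As shown in \cite{BurkeWalker2}, an $R$-module with a finite $Q$-free resolution $F$ corresponds to the matrix factorization $F \otimes_Q \Gamma$ defined by a system of higher homotopies. Thus the functor is essentially surjective, and $k$ corresponds to $K$. The proof of \cite[Theorem 1]{BurkeWalker1} shows that every morphism $X \to Y$ in $\sing(R)$ is a fraction $X \leftarrow X' \to Y$ in $\MF(\Gamma,W)$, where $X'$ is the tensor product of $X$ with a truncated Koszul complex on monomials in the $\chi_i$. Hence the functor induced on the quotient of $\HMF(\Gamma,W)$ by the kernel is full. It kills no nonzero object, so it is also faithful.

Since $R$ is a complete Gorenstein isolated singularity, $\sing(R)$ is idempotent complete and generated by $k$; see \cite[Appendix A]{KMV}. Finally, evaluation at $\theta_1\cdots\theta_n$ gives a surjective chain map $\Hom_\Gamma(K,X) \to \Sigma^{-n}X/\n X$. With respect to the exterior degree, which is bounded, the leading part of the differential is the Koszul differential on $x_1,\dots,x_n$. This part is exact on the kernel. So the kernel is acyclic, which gives the second isomorphism.
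\end{proof}

\subsection*{The blow-up}

We work with the extended Rees algebra of $\n$, with a square root of the Rees parameter adjoined:
$$A=\Gamma[e,z_1,\dots,z_n]/(x_1-e^2z_1,\dots,x_n-e^2z_n).$$
The element $e$ is a non-zerodivisor, and we have $A/eA=k[z,\chi]$ and $A[e^{-1}]=\Gamma[e^{\pm1}]$. Thus $A$ is regular of finite dimension. The variables $e$ and $z_j$ have degree zero. There is a second grading, by \emph{weight}, in which $\Gamma$, $e$ and $z_j$ have weights $0$, $-1$ and $2$. All $A$-modules will be bigraded, and $\Hom$ denotes the span of the bihomogeneous maps. Completions are taken separately in each bidegree. Differentials of factorizations of $W$, and morphisms between them, have weight zero.

Call an $A$-module \emph{complete} if it is $e$-torsion-free and $e$-adically complete. By successive approximation, a complex of complete modules is exact at every place where its reduction modulo $e$ is exact.

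Let $\check C_z$ be the \v Cech complex $\bigoplus_i A_{z_i} \to \bigoplus_{i<j} A_{z_iz_j} \to \cdots$, and put $B=\check C_z \otimes_\Gamma \check C_\chi$. With the cup product, this is a dg $A$-algebra which is flat over $A$. We write $B^q$ for its part of \v Cech degree $q$. For an $e$-torsion-free $A$-module $M$, let $M_B$ be the $e$-adic completion of $M \otimes_A B$. For $X \in \MF(\Gamma,W)$, we write $X_A=X \otimes_\Gamma A$ and $X_B=(X_A)_B$.

Let $\cK(W)$ be the homotopy category of complete right $B$-modules with a differential of degree one that satisfies the Leibniz rule and has square $W$. It is triangulated by mapping cones, and contains every $X_B$. If $Y \in \cK(W)$, then $Y/eY$ is a complex. Let $\cT(W)$ be the Verdier quotient of $\cK(W)$ by the objects for which this complex is acyclic. Then $Y \mapsto \HH^*(Y/eY)$ is a functor on $\cT(W)$. The K\"unneth formula gives
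\begin{equation}\label{Eq:kunneth}
\HH^*(X_B/eX_B) \simeq h(X) \otimes_k \HH^*(\check C_z/e\check C_z),
\end{equation}
and the part of weight zero is $h(X)$.

\begin{lemma}\label{Lem:koszul}
Let $Y$ be an object in $\cK(W)$.
\begin{enumerate}
\item The cohomology of $\Hom_B(K_B,Y)=\Hom_\Gamma(K,Y)$ is annihilated by $e^{2n}$.
\item $\Hom_{\cT(W)}(K_B,\Sigma^iK_B) \simeq h^{i-n}(K)$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Filter $Y$ by the subfactorizations $Y\cdot\check C_z^{\ge q}$. There are $n$ subquotients. On each of them, right multiplication by an element of $\check C_z^0=\prod A_{z_j}$ commutes with the differential. Let $a_j \in \check C^0_z$ be $z_j^{-1}$ in the $j$th factor and zero in the others. Then $e^2=\sum x_ja_j$, and each $x_j$ is nullhomotopic on $K$. So $e^2$ is nullhomotopic on each of the $n$ subquotients of $\Hom_\Gamma(K,Y)$.

(2) Modulo $e$, the complex $\Hom_\Gamma(K,Y)$ is a finite sum of shifts of $Y/eY$. It is therefore acyclic when $Y/eY$ is. Hence the morphisms out of $K_B$ are the same in $\cK(W)$ and $\cT(W)$. The space in question is thus $\HH^i(\Hom_\Gamma(K,K) \otimes_\Gamma \widehat B_0)$, where $\widehat B_0$ is the part of weight zero of the completion of $B$.

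By Lemma \ref{Lem:BW}, it suffices to show that $\check C_\chi \to \widehat B_0$ is a quasi-isomorphism. Fix the degree in the $\chi_i$. The cohomology of $\check C_\chi$ does not change under $\n$-adic completion, because line bundles on $\PP^{c-1}_k$ have finite dimensional cohomology. Now filter the completion by the powers of $\n$, and $\widehat B_0$ by divisibility by the powers of $e^2$. The map on the $j$th subquotients is a quasi-isomorphism, since $\HH^*(\PP^{n-1}_k,\mathcal O(j))=\n^j/\n^{j+1}$ for $j \ge 0$. Both filtrations are complete, and the claim follows.
\end{proof}

\section{Equivalences}\label{Sec:main}

Let $f'$ be a perturbation of $f$, and put $W'=\sum\chi_if_i'$. We shall embed the singularity categories of both $Q/(f)$ and $Q/(f')$ in $\cT(W')$, with the same image. Throughout, we put
$$N=n+c-1, \qquad b=m+2n+1.$$

In $A$ we have $W=e^{2m}w$, where the reduction of $w$ modulo $e$ is $\overline w=\sum \chi_if_i^*(z)$. For $X \in \MF(\Gamma,W)$, define
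$$\widetilde D=e^{-m}D, \qquad \widetilde X=X_A+\widetilde D X_A \subseteq e^{-m}X_A.$$
Then $(\widetilde X,\widetilde D)$ is a finitely generated $e$-torsion-free factorization of $w$, with $\widetilde D$ of weight $m$. It need not be projective, so we resolve it.

A factorization of $w$ is the same as a bigraded module over $A'=A[s]/(s^2-w)$, where $s$ has degree one and weight $m$. Every such module $M$ is a quotient of the $A$-free module $A' \otimes_k M$. Repeat this with the kernel, $r=\dim A$ times in all, and keep the last kernel. This gives an exact sequence
$$0 \to P_r \xrightarrow{\partial} \cdots \xrightarrow{\partial} P_0 \to \widetilde X \to 0$$
of factorizations of $w$ in which the $P_i$ are projective over $A$, usually of infinite rank. The sequence is a $k$-linear functor of $X$.

Let $\Pi X=\bigoplus \Sigma^iP_i$, so that $\partial$ and $\widetilde D$ anticommute. With the differential $\partial+e^m\widetilde D$, this is a factorization of $W$ which maps onto $(\widetilde X,D)$. Let $\Omega X \subseteq \Pi X$ be the preimage of $X_A$. It contains $e^m \Pi X$, and so
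\begin{equation}\label{Eq:sandwich}
e^m(\Pi X)_B \subseteq (\Omega X)_B \subseteq (\Pi X)_B.
\end{equation}
The kernel of $\Omega X \to X_A$ is the total factorization of a bounded exact complex of $e$-torsion-free factorizations. Hence the natural map $(\Omega X)_B \to X_B$ is a quasi-isomorphism modulo $e$.

For two matrix factorizations $X$ and $Y$, consider the complex of complete modules
$$E=E(X,Y)=\Hom_B((\Pi X)_B,(\Pi Y)_B)=\Hom_A(\Pi X,(\Pi Y)_B).$$
Give $P_i \otimes B^q$ the \emph{height} $q-i$, and let $E^a$ consist of the maps that raise the height by $a$. Only finitely many of the $E^a$ are nonzero, and heights add under composition. The differential of $E$ is
$$\dd=\dd'+e^m\dd''.$$
Here $\dd' \colon E^a \to E^{a+1}$ is the graded commutator with the sum of $\partial$ and the \v Cech differential, and $\dd'' \colon E^a \to E^a$ is the graded commutator with $\widetilde D$. These two maps anticommute and have square zero.

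\begin{lemma}\label{Lem:exact}
The complex $(E,\dd')$ is exact at $E^a$ for $a \ge N$, and the complex $(E^a,\dd'')$ is acyclic for every $a$.
\end{lemma}

\begin{proof}
It suffices to prove both statements modulo $e$. Put $\overline A=k[z,\chi]$, and let a bar denote reduction modulo $e$. As $\Pi X$ is projective, we have $\overline E=\Hom_{\overline A}(\overline{\Pi X},\overline{\Pi Y}\otimes_{\overline A} \overline B)$.

The modules $\widetilde X$ and $\widetilde Y$ are $e$-torsion-free, so their resolutions reduce to projective resolutions of the finitely generated $\overline A$-modules $\widetilde X/e\widetilde X$ and $\widetilde Y/e\widetilde Y$. To compute the $\dd'$-cohomology, we may replace the first resolution by a finite one of finite rank, and the second by the module it resolves. Split the modules according to the parities of the degree and the weight. In each bidegree we then obtain a sum of \v Cech complexes, whose cohomology in height $a$ is $\Ext^a$ between coherent sheaves on $\PP^{n-1}_k \times \PP^{c-1}_k$. This variety is smooth of dimension $N-1$, so $\Ext^a$ vanishes for $a \ge N$ by Serre duality.

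For the second statement, let $P$ be a term in the resolution of $\widetilde Y$, and let $v$ be one of the derivations $\partial/\partial z_j$ or $\partial/\partial\chi_i$ of $\overline A$. The projective module $\overline P$ has a homogeneous connection $\nabla$ along $v$. The map $\nabla\widetilde D-\widetilde D\nabla$ is $\overline A$-linear, and it is a nullhomotopy for multiplication by $v(\overline w)$. Since $f$ is ordinary, the elements $v(\overline w)$ have no common zero with $z \neq 0$ and $\chi \neq 0$. They therefore generate the unit ideal in each of the localizations of $\overline A$ that occur in $\overline B$. Thus $\overline P \otimes \overline B{}^q$ is a contractible factorization of $\overline w$ for every $q$, and the statement follows.
\end{proof}

For an integer $u$, define the subcomplex
$$L_u=L_u(X,Y)=\bigoplus_a e^{\max(u-am,\,b)}E^a$$
of $E$. The $L_u$ decrease, are $e$-adically closed, and tend to zero as $u \to \infty$. Under composition we have $L_uL_v \subseteq L_{u+v}$, and composition with an element of $E^0$ preserves $L_u$. The following estimate is the key step.

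\begin{proposition}\label{Prop:estimate}
If $u \ge Nm+b$, then every cycle in $L_u$ is the boundary of an element of $L_{u-m}$.
\end{proposition}

\begin{proof}
Let $\zeta=\sum \zeta_a$ be a cycle in $L_u$. Its highest component $\zeta_a$ satisfies $\dd'\zeta_a=0$. Suppose that $a \ge N$, and put $\mu=\max(u-am,b)$. By Lemma \ref{Lem:exact} we can write $\zeta_a=\dd'\eta$ with $\eta \in e^\mu E^{a-1}$. Then $\eta \in L_{u-m}$ and $e^m\dd''\eta \in L_u$, so $\zeta-\dd\eta$ is a cycle in $L_u$ with components only in heights less than $a$. We may therefore assume that $\zeta_a=0$ for $a \ge N$.

Put $Z^a=E^a$ for $a<N-1$, put $Z^{N-1}=E^{N-1} \cap \Ker \dd'$, and put $Z^N=0$. Every $(Z^a,\dd'')$ is acyclic by Lemma \ref{Lem:exact}. For $a=N-1$, this follows from the finite exact sequence
$$0 \to Z^{N-1} \to E^{N-1} \xrightarrow{\dd'} E^N \xrightarrow{\dd'} \cdots \to 0.$$
We have $\zeta_a \in e^{u-am}Z^a$ for all $a<N$. The lowest component $\zeta_a$ satisfies $\dd''\zeta_a=0$, so $\zeta_a=e^m\dd''\eta$ for some $\eta \in e^{u-m-am}Z^a$. Since $u-m-am \ge u-Nm \ge b$, the element $\eta$ lies in $L_{u-m}$. Moreover $\dd'\eta \in e^{u-(a+1)m}Z^{a+1}$. Thus $\zeta-\dd\eta$ has the same form as $\zeta$, with components only in heights greater than $a$. After finitely many steps nothing is left.
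\end{proof}

Now suppose that $f_i'-f_i \in \n^p$ for all $i$, where
\begin{equation}\label{Eq:bound}
2p > (n+c+3)m+2n.
\end{equation}
Then $f'$ is also ordinary of order $m$.

\begin{proposition}\label{Prop:functor}
There is a $k$-linear triangle functor $\Phi \colon \sing(R) \to \cT(W')$ with the following properties, for $X \in \MF(\Gamma,W)$.
\begin{enumerate}
\item The objects $\Phi X$ and $(\Omega X)_B$ have the same underlying $B$-module, and their differentials agree modulo $e^{2n+1}$.
\item There is a natural $k[\chi]$-linear isomorphism between $h(X)$ and the part of weight zero of $\HH^*(\Phi X/e\Phi X)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $t=2p$. Then \eqref{Eq:bound} says that $t-3m \ge Nm+b$; in particular $t>2m$. Multiplication by $G=W'-W$ lies in $e^tE^0 \subseteq L_t(X,X)$. All the maps chosen below are homogeneous of weight zero.

Given elements $\delta_X \in L_{t-m}(X,X)$ and $\delta_Y \in L_{t-m}(Y,Y)$ of degree one, put
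$$\dd_\delta\zeta=\dd\zeta+\delta_Y\zeta-(-1)^{|\zeta|}\zeta\delta_X.$$
We claim that for $u \ge t-3m$,
\begin{equation}\label{Eq:approx}
\zeta \in L_u \text{ and } \dd_\delta\zeta=0 \quad \Longrightarrow \quad \zeta-\dd_\delta\eta \in L_{u+t-2m} \text{ for some } \eta \in L_{u-m}.
\end{equation}
Indeed, $\dd\zeta$ is a cycle in $L_{u+t-m}$, so Proposition \ref{Prop:estimate} gives $\dd\zeta=\dd\zeta'$ with $\zeta' \in L_{u+t-2m}$. A second application gives $\zeta-\zeta'=\dd\eta$ with $\eta \in L_{u-m}$. As $\dd_\delta\eta-\dd\eta \in L_{u+t-2m}$, the claim follows.

\emph{Objects.} We find $\delta \in L_{t-m}(X,X)$ of degree one with $\dd\delta+\delta^2=G$. Start with $\delta=0$, and suppose that the error $\zeta=\dd\delta+\delta^2-G$ lies in $L_u$ for some $u \ge t$. It satisfies $\dd_\delta\zeta=0$. Take $\eta$ as in \eqref{Eq:approx}. The error of $\delta-\eta$ is $\zeta-\dd_\delta\eta+\eta^2$, which lies in $L_{u+t-2m}$. The process therefore converges to a solution. Fix a solution $\delta_X$ for every $X$. Now $\dd_\delta^2=0$, and iteration of \eqref{Eq:approx} shows the following:
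\begin{equation}\label{Eq:twisted}
\text{for $u \ge t-3m$, every $\dd_\delta$-cycle in $L_u$ lies in $\dd_\delta(L_{u-m})$.}
\end{equation}

Every element of every $L_u(X,Y)$ is divisible by $e^b$. By \eqref{Eq:sandwich}, it maps $(\Omega X)_B$ into $e^{2n+1}(\Omega Y)_B$. We may therefore define $\Phi X \in \cK(W')$ by adding $\delta_X$ to the differential of $(\Omega X)_B$, and (1) holds. For the same reason, all the maps and homotopies below restrict to these submodules.

\emph{Morphisms.} A morphism $\alpha \colon X \to Y$ in $\MF(\Gamma,W)$ induces a $\dd$-cycle $\Pi\alpha \in E^0$. A \emph{lift} of $\alpha$ is a $\dd_\delta$-cycle $\widehat\alpha \in \Pi\alpha+L_{t-2m}$ of degree zero. Since $\dd_\delta(\Pi\alpha) \in L_{t-m}$, lifts exist by \eqref{Eq:twisted}, and two lifts of $\alpha$ differ by an element of $\dd_\delta(L_{t-3m})$. Composites and $k$-linear combinations of lifts are lifts, and the identity lifts the identity. We thus obtain a $k$-linear functor $\Phi \colon \MF(\Gamma,W) \to \cK(W') \to \cT(W')$.

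Modulo $e$, the object $\Phi X$ equals $(\Omega X)_B$, and $\widehat\alpha$ equals the map induced by $\alpha$. So there is a natural isomorphism $\HH^*(\Phi X/e\Phi X) \simeq \HH^*(X_B/eX_B)$, and (2) follows from \eqref{Eq:kunneth}. If $X$ is zero in $\sing(R)$, for instance if it is contractible, then $h(X)=0$ by Lemma \ref{Lem:BW}. In that case \eqref{Eq:kunneth} shows that $\Phi X$ is zero in $\cT(W')$.

\emph{Triangles.} It remains to construct the maps $\omega$ of Lemma \ref{Lem:delta}. Take a short exact sequence $X \xrightarrow{\alpha} Y \xrightarrow{\beta} Z$, and choose lifts $\widehat\alpha$ and $\widehat\beta$. Their composite is a lift of zero, so $\widehat\beta\widehat\alpha=\dd_\delta\sigma$ with $\sigma \in L_{t-3m}$. This gives a morphism
$$q=\left[\begin{smallmatrix} \sigma & \widehat\beta \end{smallmatrix}\right] \colon C_{\widehat\alpha} \to \Phi Z,$$
where $C_{\widehat\alpha}$ is the cone of $\widehat\alpha \colon \Phi X \to \Phi Y$. The map $\sigma$ vanishes modulo $e$, and the sequence $X_B \to Y_B \to Z_B$ remains short exact modulo $e$. Hence $q$ is a quasi-isomorphism modulo $e$, that is, an isomorphism in $\cT(W')$. With $\pi \colon C_{\widehat\alpha} \to \Sigma\Phi X$ the projection, the map $\omega=\pi q^{-1}$ completes the image of the sequence to a distinguished triangle.

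To prove naturality, let $(\phi_1,\phi_2,\phi_3)$ be a morphism to a second short exact sequence, whose data we mark with primes. Choose lifts $\widehat\phi_i$. There are $\kappa,\lambda \in L_{t-3m}$ with
$$\dd_\delta\kappa=\widehat\phi_2\widehat\alpha-\widehat\alpha'\widehat\phi_1, \qquad \dd_\delta\lambda=\widehat\phi_3\widehat\beta-\widehat\beta'\widehat\phi_2.$$
Then $\psi=\left[\begin{smallmatrix} \widehat\phi_1 & 0 \\ \kappa & \widehat\phi_2 \end{smallmatrix}\right]$ is a morphism $C_{\widehat\alpha} \to C_{\widehat\alpha'}$ with $\pi'\psi=(\Sigma\widehat\phi_1)\pi$. Subtracting the boundary of $\left[\begin{smallmatrix} 0 & \lambda \end{smallmatrix}\right]$ from $\widehat\phi_3q-q'\psi$ leaves $\left[\begin{smallmatrix} \nu & 0 \end{smallmatrix}\right]$, where
$$\nu=\widehat\phi_3\sigma-\sigma'\widehat\phi_1-\widehat\beta'\kappa-\lambda\widehat\alpha \in L_{t-3m}.$$
The defining equations give $\dd_\delta\nu=0$, so $\nu \in \dd_\delta(L_{t-4m})$ by \eqref{Eq:twisted}. Hence $\widehat\phi_3q$ and $q'\psi$ are homotopic, and $\omega'\widehat\phi_3=(\Sigma\widehat\phi_1)\omega$ in $\cT(W')$. By Lemma \ref{Lem:delta} we obtain a triangle functor on $\HMF(\Gamma,W)$, and by Lemma \ref{Lem:BW} it descends to $\sing(R)$.
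\end{proof}

Next we determine the image of $\Phi$. Write $W'=\sum x_jw_j'$ with $w_j'-w_j \in \n^{p-1}\Gamma$, and let $K'$ be the corresponding Koszul factorization.

\begin{proposition}\label{Prop:ff}
The functor $\Phi$ is fully faithful, and $\Phi K \simeq K'_B$. Its essential image is the thick subcategory of $\cT(W')$ generated by $K'_B$.
\end{proposition}

\begin{proof}
The functor $\Hom_\Gamma(K,-)$ takes the kernel of $\Omega K \to K_A$ to an acyclic complex. Therefore this map has a section $\rho$ which is a morphism of factorizations of $W$. The factorizations $K$ and $K'$ have the same underlying module, so we may view $\rho$ as an element of the complex $\Hom_\Gamma(K',\Phi K)$. By Proposition \ref{Prop:functor}(1), and since $2(p-1) \ge 2n+1$, the boundary of $\rho$ has the form $e^{2n+1}\zeta$. Here $\zeta$ is a cycle, so $e^{2n}\zeta$ is the boundary of some $\eta$ by Lemma \ref{Lem:koszul}(1). Then $\rho-e\eta$ is a cycle, and defines a morphism $K'_B \to \Phi K$. Modulo $e$, it is a section of the quasi-isomorphism induced by $\Omega K \to K_A$. It is therefore an isomorphism in $\cT(W')$.

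By Lemmas \ref{Lem:BW} and \ref{Lem:koszul}(2), and since $h(K)=h(K')$, the $k$-linear map
$$\Hom_{\sing(R)}(K,\Sigma^iK) \to \Hom_{\cT(W')}(\Phi K,\Sigma^i\Phi K)$$
has source and target of the same finite dimension. Suppose that $\phi$ lies in its kernel. The isomorphisms in Lemma \ref{Lem:BW} and Proposition \ref{Prop:functor}(2) are natural on $\MF(\Gamma,W)$, and hence on its localization $\sing(R)$. The latter gives $h(\phi)=0$. The former then gives $\Hom_{\sing(R)}(K,\phi)=0$, so $\phi=0$. The displayed map is thus bijective for all $i$.

As $K$ generates $\sing(R)$, the functor $\Phi$ is fully faithful. As $\sing(R)$ is idempotent complete, the essential image is thick, and it is generated by $\Phi K$.
\end{proof}

We can now prove the determinacy theorem.

\begin{theorem}\label{Thm:determinacy}
Let $k$ be a field, $Q=k[[x_1,\dots,x_n]]$, and $f=(f_1,\dots,f_c)$ an ordinary sequence of order $m$. Let $f'=(f_1',\dots,f_c')$ satisfy $f_i'-f_i \in \n^p$ for all $i$, where $2p>(n+c+3)m+2n$. Then there is a $k$-linear equivalence of triangulated categories
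$$\sing(Q/(f)) \simeq \sing(Q/(f'))$$
which takes the residue field to the residue field.
\end{theorem}

\begin{proof}
Apply Proposition \ref{Prop:ff} to the pair $(f,f')$ and to the pair $(f',f')$. Both singularity categories are then equivalent to the thick subcategory of $\cT(W')$ generated by $K'_B$, and both residue fields correspond to $K'_B$.
\end{proof}

It remains to show that such perturbations can change the ring. Suppose that the $f_i$ are forms of degree $m$, and view $f$ as an element of $k[x]^c$. The first order deformations of $f$ form the graded module
$$T^1=k[x]^c \Big/ \Big( (f_1,\dots,f_c)k[x]^c+\sum_j k[x]\,\frac{\partial f}{\partial x_j} \Big).$$
The stabilizer $\mathcal G$ of $f$ in $\GL_c \times \GL_n$ acts on each graded part $T^1_p$. For $g \in (\n^p)^{\oplus c}$, let $[g] \in T^1_p$ be the class of the part of $g$ of degree $p$. The next lemma is a standard leading term argument.

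\begin{lemma}\label{Lem:orbit}
Suppose that $k$ has characteristic zero and that $p>m$, and let $g,g' \in (\n^p)^{\oplus c}$. If the $k$-algebras $Q/(f+g)$ and $Q/(f+g')$ are isomorphic, then $[g]$ and $[g']$ lie in the same $\mathcal G$-orbit.
\end{lemma}

\begin{proof}
The isomorphism lifts to an automorphism $\phi$ of $Q$. Hence $f+g'=\gamma(f+g)$, where $\gamma$ is the operator $v \mapsto U\phi(v)$ on $Q^c$ for some $U \in \GL_c(Q)$. The terms of degree $m$ show that the linear part $\gamma_0$ of $\gamma$ lies in $\mathcal G$. After replacing $g$ by $\gamma_0g$ and $\gamma$ by $\gamma\gamma_0^{-1}$, we may assume that $\gamma_0=1$. Then $\gamma=\exp(\xi_i+\xi_{i+1}+\cdots)$ for some $i \ge 1$, where $\xi_j$ is the sum of a derivation and a matrix, both raising degrees by $j$.

If $i<p-m$, then the terms of degree $m+i$ give $\xi_if=0$. So $\exp(\xi_i)$ fixes $f$, and it changes $g$ only in degrees greater than $p$. Replacing $g$ by $\exp(\xi_i)g$ and $\gamma$ by $\gamma\exp(-\xi_i)$, we can increase $i$. When $i=p-m$, the terms of degree $p$ give $[g']-[g]=[\xi_if]=0$.
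\end{proof}

We are ready for the main result.

\begin{theorem}\label{Thm:main}
Let $k$ be a field of characteristic zero, and let $d \ge 2$, $c \ge 2$ and $s \ge 1$ be integers. Put $n=d+c$ and $Q=k[[x_1,\dots,x_n]]$. Then there exist $f \in k[x]^c$ and a finite dimensional subspace $V \subseteq k[x]^c$ such that the rings $R_g=Q/(f+g)$, for $g \in V$, have the following properties.
\begin{enumerate}
\item Every $R_g$ is an isolated complete intersection singularity of dimension $d$ and codimension $c$.
\item The $k$-linear triangulated categories $\sing(R_g)$ are all equivalent.
\item For every $g \in V$, the elements $g' \in V$ with $R_{g'} \simeq R_g$ as $k$-algebras lie in a Zariski closed subset of codimension at least $s$ in $V$.
\end{enumerate}
In particular, infinitely many of the $R_g$ are pairwise non-isomorphic.
\end{theorem}

\begin{proof}
Choose vectors $a_1,\dots,a_n \in k^c$ of which any $c$ are linearly independent, and put $f=\sum_j x_j^ma_j$. A nonzero common zero of the $f_i$ has at least $c+1$ nonzero coordinates, and $\partial f/\partial x_j=mx_j^{m-1}a_j$. So $f$ is ordinary of order $m$.

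Put $y_j=x_j^m$. The ring $S=k[y_1,\dots,y_n]/(f_1,\dots,f_c)$ is a polynomial ring in $d$ variables, which we grade by the degree in the $y_j$. Consider the graded $S$-module
$$M=S^c/(y_1a_1,\dots,y_na_n).$$
The $n$ relations add up to zero in $S^c$, so $n-1$ of them suffice. Therefore
$$\dim_kM_{c-1} \ge c\binom{n-2}{c-1}-(n-1)\binom{n-3}{c-2}=\binom{n-3}{c-1},$$
and this is positive because $d \ge 2$.

The module $T^1$ is graded by the exponents of the $x_j$ modulo $m$. If $0 \le r_j \le m-2$ for all $j$, then multiplication by $x_1^{r_1}\cdots x_n^{r_n}$ identifies $M$ with the component of $T^1$ indexed by $(r_1,\dots,r_n)$. For $0 \le l \le m-2$, put
$$p=(c-1)m+n(m-2)-l.$$
By counting the tuples with $\sum (m-2-r_j)=l$, we obtain $\dim_kT^1_p \ge \binom{n-1+l}{l}$. Fix $l$ so large that this is at least $s+n^2+c^2$. For this $p$, the inequality \eqref{Eq:bound} reads
$$(n+c-5)m>6n+2l.$$
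Since $n+c=d+2c \ge 6$, it holds for all large $m$. Fix such an $m \ge l+2$, and let $V$ be a space of vectors of forms of degree $p$ which maps isomorphically onto $T^1_p$.

Every $f+g$ is ordinary, which gives (1), and (2) follows from Theorem \ref{Thm:determinacy}. Lemma \ref{Lem:orbit} gives (3), since $\dim \mathcal G \le n^2+c^2$. Finally, as $k$ is infinite, $V$ is not a finite union of proper closed subsets.
\end{proof}

The equivalences are compatible with the categories of matrix factorizations studied in \cite{BerghJorgensen}. In the next statement, $\HMF$ denotes the usual homotopy category of ungraded matrix factorizations.

\begin{corollary}\label{Cor:support}
Suppose that $k$ is algebraically closed. Then the equivalence in \emph{Theorem \ref{Thm:determinacy}} preserves support varieties, and it restricts to a triangle equivalence
$$\HMF(Q/(f_2,\dots,f_c),f_1) \simeq \HMF(Q/(f_2',\dots,f_c'),f_1').$$
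\end{corollary}

\begin{proof}
If $X$ corresponds to the $R$-module $M$, then by Lemma \ref{Lem:BW} and \cite[Theorem 2]{BurkeWalker2}, a shift of $h(X)$ agrees in high degrees with $\Ext^*_R(k,M)$, with the $\chi_i$ acting as the Eisenbud operators. By \cite{AvramovBuchweitz}, this module determines the support variety of $M$. Proposition \ref{Prop:functor}(2) shows that the equivalence preserves $h$. By \cite[Theorem 3.5]{BerghJorgensen}, each of the two homotopy categories is equivalent to the subcategory of the objects whose variety meets the hyperplane $\chi_1=0$ only at the origin.
\end{proof}

\begin{example}\label{Ex:surface}
Let $Q=\mathbb C[[x_1,x_2,x_3,x_4]]$, and put
$$f_1=x_1^{25}+x_3^{25}+x_4^{25}, \qquad f_2=x_2^{25}+x_3^{25}-x_4^{25}, \qquad g=x_2^{25}(x_1x_2x_3x_4)^{23}.$$
The rings $Q/(f_1,f_2)$ and $Q/(f_1+g,f_2)$ are normal surface singularities. We have $p=117$ and $2p=234>9\cdot25+8$, so their singularity categories are equivalent.

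In the notation of the proof of Theorem \ref{Thm:main}, the class of $(g,0)$ in $T^1_{117}$ corresponds to $(y_2,0) \in M_1$. The relations in $M_1$ are spanned by $(y_1,0)$, $(0,y_2)$ and $(y_3,y_3)$, and any two of the $y_j$ are linearly independent in $S$. The class is therefore nonzero, and by Lemma \ref{Lem:orbit} the two $\mathbb C$-algebras are not isomorphic.
\end{example}

\end{document}
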